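# Unconditional blow-up above the critical mass for degenerate Keller–Segel equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the aggregation–diffusion equation with Riesz attraction $|x|^{-\gamma}$ and mass-critical porous-medium diffusion, for all $d\ge1$ and $0<\gamma<d$. We prove that every solution of supercritical mass blows up in finite time. No symmetry, moment or sign condition on the energy is assumed. For the Newtonian kernel this settles a problem left open by Blanchet, Carrillo and Laurençot. For $d=1$ it is the continuum version of a theorem of Calvez and Gallouët on particle systems. We also prove that every global subcritical solution is asymptotically self-similar, and that every global critical solution approaches the family of steady states. The main tool is a classification of the weak limits of Palais–Smale sequences of the free energy.

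## 1. Introduction

Fix $d\ge1$ and $0<\gamma<d$, and put
$$m=1+\frac\gamma d,\qquad \alpha=\frac1{\gamma+2},\qquad K(x)=\frac{|x|^{-\gamma}}\gamma .$$
We consider nonnegative solutions of
$$\partial_t\rho=\Delta\rho^m-\operatorname{div}(\rho\,\nabla K*\rho)\qquad\text{in }\mathbb R^d. \tag{1.1}$$
For $\gamma=d-2$ this is, after normalizing constants, the Keller–Segel system with the critical exponent $m=2-2/d$. It is the Wasserstein gradient flow of
$$F=H-W,\qquad H(\rho)=\frac1{m-1}\int\rho^m,\qquad W(\rho)=\frac12\iint K(x-y)\rho(x)\rho(y).$$
Write $\mathcal S_{\lambda,y}\rho(x)=\lambda^d\rho(y+\lambda x)$ and $\mathcal S_\lambda=\mathcal S_{\lambda,0}$. These maps preserve mass and multiply both $H$ and $W$ by $\lambda^\gamma$. The *critical mass* $M_c$ is the largest constant for which
$$W(\rho)\le\big(\|\rho\|_1/M_c\big)^{2-m}H(\rho)\qquad\text{for all }0\le\rho\in L^1\cap L^m. \tag{1.2}$$

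### Previous results

For the Newtonian kernel, Blanchet, Carrillo and Laurençot [BCL] proved global existence for mass $M\le M_c$, and blow-up for data of negative energy. They left three questions open:

- Can a solution with $M>M_c$ and positive energy be global?
- Does the self-similar solution attract all solutions with $M<M_c$?
- How do solutions with $M=M_c$ behave for large time? In particular, can their second moment diverge?

Bedrossian and Kim [BK] proved that all *radial* supercritical solutions blow up. Yao [Y] proved convergence for radial compactly supported data with $M\le M_c$, and for compactly supported nonradial data of small mass. She also proved a global $L^\infty$ bound at the critical mass. These works use comparison principles for the Newtonian kernel. Blow-up of all supercritical solutions is listed as open in the survey [CCY], and again in December 2025 in [EFS]. For the classical two-dimensional model it is known (see [We]); there the derivative of the second moment depends on the mass alone.

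For general $\gamma$, the variational theory is due to Calvez, Carrillo and Hoffmann [CCH1]. For uniqueness of profiles when $\gamma\ge d-2$, see [BCL, CCH2, CCH3, CGHMV]. Calvez and Gallouët [CG] proved unconditional blow-up for a particle discretization in $d=1$, apart from finitely many values of the coupling constant. They left the continuum problem open.

### Solutions

Let $k(z)=-\nabla K(z)=z|z|^{-\gamma-2}$ and $k_r=k\mathbf 1_{\{|z|>r\}}$. Let
$$\mathcal A=\{\rho\ge0:\ \rho\in L^1,\ \rho^m\in W^{1,1}\}.$$
For $\rho\in\mathcal A$, the functions $\rho\,(k_r*\rho)$ converge in $L^1$ as $r\to0$ (Lemma 2.1). Define the gradient $g=g[\rho]$ and the dissipation $D$ by
$$\rho g=\nabla\rho^m+\lim_{r\to0}\rho\,(k_r*\rho),\qquad D(\rho)=\int\rho|g|^2 .$$

**Definition.** A *solution* on $[0,T)$ is a narrowly continuous curve of nonnegative densities $\rho(t)\in L^1\cap L^m$ of constant mass $M>0$, with $\rho(t)\in\mathcal A$ for a.e. $t$, such that:

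1. There is a nonincreasing $f:[0,T)\to\mathbb R$ with $F(\rho(t))\le f(t)$ for all $t$, and with $F(\rho(t))=f(t)$ and $f'(t)\le-D(\rho(t))$ for a.e. $t$.
2. $\partial_t\rho=\operatorname{div}(\rho g)$ in the sense of distributions.

These are weak solutions satisfying the energy inequality. Section 9 shows that the class contains the free energy solutions of [BCL]. It also constructs, for every $\gamma$ and every datum in $L^1\cap L^m$ with finite second moment, a solution that continues as long as $\|\rho(t)\|_m$ stays bounded. That solution is global if $M\le M_c$.

### Results

**Theorem 1 (blow-up).** *Let $M>M_c$. There is no solution of mass $M$ on $[0,\infty)$. More precisely, there are $\varepsilon,C>0$, depending only on $d,\gamma,M$, such that every solution of mass $M$ on $[0,T)$ satisfies*
$$\int_{|x|>R}\rho(0)\le\varepsilon\quad\Longrightarrow\quad T\le CR^{\gamma+2}.$$

In particular $T\le C'\big(\int|x|^2\rho(0)\big)^{1+\gamma/2}$. Every maximal free energy solution of [BCL, Theorem 2.4] with $M>M_c$ therefore has $\|\rho(t)\|_m\to\infty$ in finite time.

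**Theorem 2 (profiles).** *For $M<M_c$, the functional $F+\frac\alpha2\int|x|^2\rho$ has a unique minimizer $U_M$ of mass $M$. The minimizers of $F$ of mass $M_c$ are the translates and dilates of one compactly supported radial density $Q$, normalized by $H(Q)=1$.*

Uniqueness appears to be new for $\gamma<d-2$. Our proof covers all $\gamma$.

**Theorem 3 (asymptotics).** *Let $\rho$ be a solution of mass $M$ on $[0,\infty)$.*

1. *If $M<M_c$, then $\mathcal S_{t^\alpha}\rho(t)\to U_M$ in $L^1\cap L^m$.*
2. *If $M=M_c$, put $\lambda(t)=H(\rho(t))^{-1/\gamma}$. There are points $x(t)$ such that $\mathcal S_{\lambda(t),x(t)}\rho(t)\to Q$ in $L^1\cap L^m$. Moreover $\lambda(t)=o(t^\alpha)$, and $\lambda(t)$ has a limit $\lambda_\infty\in(0,\infty]$. If $\lambda_\infty<\infty$, then $\rho(t)$ converges in $L^1\cap L^m$ to a steady state.*
3. *If $M=M_c$, $\int|x|^2\rho(0)<\infty$ and $\int|x|^{\gamma+2}\rho(0)=\infty$, then $\lambda_\infty=\infty$. In particular the second moment diverges.*

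We do not decide whether a finite moment of order $\gamma+2$ forces $\lambda_\infty<\infty$.

### Method

As in [CG], homogeneity forces a long-lived solution to be almost self-similar at some times. After rescaling, these times give a Palais–Smale sequence, which may concentrate at many points and scales. Theorem 6.1 shows that its limit nevertheless has mass at most $M_c$. The proof has three ingredients.

- **A hidden convexity for radial densities (Section 3).** We use the height function of Delgadino, Yan and Yao [DYY]. Their interpolation is convex for $m\ge2$, whereas here $m<2$, so we use a different one.
- **An $\varepsilon$-regularity estimate (Section 4).** It yields a global Łojasiewicz inequality and excludes mass in necks. The overall pattern is that of bubbling analysis; compare [LS, ST].
- **A quantitative symmetry inequality (Section 5).** It is an infinitesimal form of continuous Steiner symmetrization [Br], which was applied to steady states in [CHVY] and to dissipation estimates in [Sh]. As in [YY], we compare the kernel with a quadratic one. The inequality involves no norm of the density, so it survives concentration.

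## 2. Preliminaries

We write $\rho(E)=\int_E\rho$, and $p'$ for the conjugate exponent. Unless stated otherwise, constants depend only on $d$, $\gamma$ and an upper bound for the mass. We have
$$g[\mathcal S_{\lambda,y}\rho](x)=\lambda^{\gamma+1}g[\rho](y+\lambda x).$$
If $\rho(t)$ is a solution, so is $\mathcal S_\lambda\rho(\lambda^{\gamma+2}t)$.

The Hardy–Littlewood–Sobolev and Hölder inequalities give, for $p,q\ge1$,
$$\iint\frac{\rho(x)\rho(y)}{|x-y|^s}\le C\|\rho\|_p^{2-m}\|\rho^m\|_q\qquad\text{if}\quad s=\gamma+\frac{d-\gamma}{p'}+\frac d{q'}<d. \tag{2.1}$$
Taking $(p,q)=(m,1)$, we see that, uniformly on bounded subsets of $L^1\cap L^m$,
$$\iint_{|x-y|<r}K(x-y)\rho(x)\rho(y)\to0\qquad(r\to0). \tag{2.2}$$
Hence $W$ is narrowly continuous on such sets.

**Lemma 2.1.** *There is $\nu>0$ such that, for $\rho\in\mathcal A$ and every bounded odd kernel $j$ with $|j(z)|\le|z|^{-\gamma-1}\mathbf 1_{\{|z|\le r\}}$,*
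$$\|\rho\,(j*\rho)\|_1\le Cr^\nu(\|\rho\|_1+\|\rho\|_m)^{2-m}\|\nabla\rho^m\|_1 .$$

*Proof.* If $\gamma<d-1$, choose $p\in(1,m]$ with $\nu=(d-\gamma)/p'<d-1-\gamma$. Use $|j(z)|\le r^\nu|z|^{-\gamma-1-\nu}$, then (2.1) with $q'=d$, then Sobolev's inequality.

If $\gamma\ge d-1$, take $q'=m/(2-m)>d$. Since $a^{m-1}|a-b|\le|a^m-b^m|$ for $a,b\geq0$,
$$\int\rho\,|\rho(\cdot-z)-\rho|\le\|\rho\|_m^{2-m}\|\rho^m(\cdot-z)-\rho^m\|_q\le C\|\rho\|_m^{2-m}|z|^{1-(d-\gamma)/m}\|\nabla\rho^m\|_1 .$$
The last step interpolates between $L^1$ and $L^{d'}$. Since $\int j=0$, integrating against $|j(z)|$ gives the claim with $\nu=(d-\gamma)/m'$. ∎

For a Lipschitz vector field $\xi$, define the first variation
$$\delta F(\rho)[\xi]=-\int\rho^m\operatorname{div}\xi+\frac12\iint k(x-y)\cdot(\xi(x)-\xi(y))\,\rho(x)\rho(y). \tag{2.3}$$
We call the first term the *pressure term*. Note that $\delta F(\rho)[x]=-\gamma F(\rho)$. For $\rho\in\mathcal A$ and $\xi\in C_c^\infty$ we have $\delta F(\rho)[\xi]=\int\rho g\cdot\xi$.

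Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$V_L(x)=\int_0^{|x|}s\chi(s/L)\,ds,\qquad \xi_L=\nabla V_L=\chi(|x|/L)\,x .$$
Then $V_L$ is bounded and nondecreasing in $L$. Also $|\xi_L|^2\le2V_L$ and $2V_L\ge\min(|x|,L)^2$. Along a solution, $I=\int V_L\rho$ satisfies
$$I'=-\int\rho g\cdot\xi_L,\qquad |I'|\le(2ID)^{1/2}. \tag{2.4}$$
Thus an initially finite second moment stays locally bounded. In that case approximation gives $\frac d{dt}\int\varphi\rho=-\delta F(\rho)[\nabla\varphi]$ whenever $\nabla\varphi$ is Lipschitz.

The next lemma is standard; compare [BCL, CCH1].

**Lemma 2.2.** *(a) For $M<M_c$, the functional $F+\frac\alpha2\int|x|^2\rho$ has a minimizer of mass $M$.*

*(b) Let $\rho_n$ have mass $M_c$, with $H(\rho_n)=1$ and $F(\rho_n)\to0$. After translations, a subsequence converges in $L^1\cap L^m$. In particular, $F$ attains its minimum $0$ at mass $M_c$.*

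*Proof.* (a) By (1.2), a minimizing sequence is tight and bounded in $L^m$. Now use the narrow continuity of $W$ and lower semicontinuity of the other terms.

(b) Since $W(\rho_n)\to1$, (2.2) and the decay of $K$ give $\sup_y\rho_n(B_1(y))\ge c>0$. After translation and extraction, $\rho_n\rightharpoonup\rho\ne0$ in $L^m$. If $R_n\to\infty$ slowly enough, then $\rho_n\mathbf 1_{B_{R_n}}\to\rho$ narrowly. By (2.2), the interaction of this part with the rest of $\rho_n$ tends to $0$.

If $\|\rho\|_1<M_c$, then (1.2) applied to both parts gives $\liminf F(\rho_n)>0$, a contradiction. So $\rho_n\to\rho$ narrowly, and $1=W(\rho)\le H(\rho)\le1$. The convergence is therefore strong in $L^m$, and in $L^1$ by tightness. ∎

## 3. Radial critical points are minimizers

"Radial decreasing" means radially symmetric and nonincreasing. For $\beta\ge0$, a nonzero density $\rho\in L^1\cap L^m$ is *$\beta$-critical* if
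$$\delta F(\rho)[\xi]+\beta\int\rho\,x\cdot\xi=0\qquad\text{for all }\xi\in C_c^\infty .$$

**Lemma 3.1.** *Let $b(r,\tilde r)$ be the mean of $K(x-y)$ over $B_r\times B_{\tilde r}$. As a function of $(r^{-\gamma},\tilde r^{-\gamma})\in(0,\infty)^2$, it is $C^1$, homogeneous of degree one, concave, and nondecreasing in each variable.*

*Proof.* Homogeneity is clear. Let $j(\tau)=\tau^{-d/2}J_{d/2}(\tau)$, so that $j'(\tau)=-\tau^{-d/2}J_{d/2+1}(\tau)$. By the Fourier transform,
$$b(r,\tilde r)=c\int_0^\infty j(r\tau)j(\tilde r\tau)\tau^{\gamma-1}d\tau,\qquad c>0.$$
Both $j$ and $j'$ are $O(\tau^{-(d+1)/2})$, so $b$ is $C^1$.

Put $s=(d-\gamma)/2$. For $r<1$, the Weber–Schafheitlin integral and Euler's integral [DLMF, 10.22.56 and 15.6.1] give, with positive constants $c_i$,
$$\begin{aligned}
-r^{\gamma+1}\partial_rb(r,1)&=c\,r^{\gamma+1-d/2}\int_0^\infty J_{d/2+1}(r\tau)J_{d/2}(\tau)\tau^{-2s}d\tau\\
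&=c_1r^{\gamma+2}\,{}_2F_1\big(1+\tfrac\gamma2,\,1-s;\,2+\tfrac d2;\,r^2\big)\\
&=c_2\int_0^{r^2}u^{\gamma/2}\Big(1-\frac u{r^2}\Big)^s(1-u)^{s-1}du .
\end{aligned}$$
The last expression increases with $r$. The left side is $\gamma$ times the derivative of $b(r,1)$ with respect to $z=r^{-\gamma}$. So $b(r,1)$ is concave in $z$ for $z>1$.

By homogeneity and symmetry, $b$ is concave on each side of the diagonal of the quadrant. Being $C^1$, it is concave on the whole quadrant. A positive concave function on the quadrant is nondecreasing in each variable. ∎

**Proposition 3.2.** *Let $\bar\rho$ be radial decreasing and $\beta$-critical, with mass $M$.*

1. *If $\beta=0$, then $M=M_c$, $F(\bar\rho)=0$, and $\bar\rho$ has compact support. Every radial decreasing minimizer of $F$ of mass $M_c$ is a dilate of $\bar\rho$.*
2. *If $\beta>0$, then $M<M_c$ and $\gamma F(\bar\rho)=\beta\int|x|^2\bar\rho$. Moreover $\bar\rho$ is the unique minimizer of $F+\frac\beta2\int|x|^2\rho$ among radial decreasing densities of mass $M$.*

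*Proof.* **The Euler–Lagrange equation.** Away from the origin, $\bar\rho$ is locally bounded and locally $BV$. The kernel $\min(K,r^{-\gamma}/\gamma)$ has gradient $-k_r$. Its difference from $K$ is supported in $\overline{B_r}$ and tends to $0$ in $L^1$. Hence, on $\mathbb R^d\setminus\{0\}$, we have $K*\bar\rho\in W^{1,1}_{loc}$ and $k_r*\bar\rho\to-\nabla K*\bar\rho$ in $L^1_{loc}$. Criticality gives
$$\nabla\bar\rho^m=\bar\rho\,\nabla\big(K*\bar\rho-\beta|x|^2/2\big)$$
there. So $\bar\rho^m$ and $K*\bar\rho$ are locally absolutely continuous functions of $|x|>0$. With $P=\frac m{m-1}\bar\rho^{m-1}$, it follows that
$$P-K*\bar\rho+\beta|x|^2/2\quad\text{is constant on }\{\bar\rho>0\}\setminus\{0\}. \tag{3.1}$$
Suppose $\beta=0$ and $\bar\rho>0$ everywhere. Letting $|x|\to\infty$ shows that the constant is $0$. Then $P\ge c|x|^{-\gamma}$, that is, $\bar\rho\ge c'|x|^{-d}$, for large $|x|$. This is not integrable, so the support is compact.

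**Layers.** Let $\rho\in L^m$ be radial decreasing of mass $M$. For $0<\sigma<M$, define $h(\sigma)$ by $\int\min(\rho,h(\sigma))=\sigma$. Let $r(\sigma)$ be the radius of the ball $\{\rho>h(\sigma)\}$. Then $h$ is convex, $h(0+)=0$, and $h'=1/|B_r|$ a.e. The layer-cake formula gives
$$H(\rho)=\frac m{m-1}\int_0^Mh^{m-1},\qquad W(\rho)=\frac12\int_0^M\!\!\int_0^M b(r(\sigma),r(\tau))\,d\sigma\,d\tau,\qquad \int|x|^2\rho=\frac d{d+2}\int_0^Mr^2 .$$
Let $\bar h,\bar r$ correspond to $\bar\rho$, and put $w=(\bar r/r)^\gamma=(h'/\bar h')^{m-1}$. For a radial function $u$, let $\langle u\rangle_r$ be its mean over $B_r$, and put
$$\Lambda u(r)=-\frac r\gamma\frac{\partial}{\partial r}\langle u\rangle_r=\frac{\langle u\rangle_r-u(r)}{m-1}.$$

Since $0<m-1<1$, Jensen's inequality gives
$$h(\sigma)^{m-1}\ge\bar h(\sigma)^{m-2}\int_0^\sigma w\,\bar h' .$$
Also $\int_\tau^M\bar h^{m-2}d\sigma=\frac1{m-1}\int(\bar\rho^{m-1}-\bar h(\tau)^{m-1})_+dx$. By Fubini's theorem,
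$$H(\rho)\ge\int_0^Mw\,\Lambda P(\bar r)\,d\sigma, \tag{3.2}$$
with equality exactly when $w$ is constant.

By Lemma 3.1, $b$ lies below its tangent planes, which pass through the origin. That is,
$$b(r(\sigma),r(\tau))\le-\tfrac1\gamma\big[w(\sigma)\bar r(\sigma)\,\partial_1b+w(\tau)\bar r(\tau)\,\partial_2b\big](\bar r(\sigma),\bar r(\tau)).$$
We have $\int_0^Mb(r,\bar r(\tau))\,d\tau=\langle K*\bar\rho\rangle_r$. This can be differentiated under the integral, because $0\le-\frac r\gamma\partial_1b\le b\le Cr^{-\gamma}$. Hence
$$W(\rho)\le\int_0^Mw\,\Lambda(K*\bar\rho)(\bar r)\,d\sigma .$$
Subtracting this from (3.2) and using (3.1), we get
$$F(\rho)\ge\frac{\beta d}{\gamma(d+2)}\int_0^Mw\,\bar r^2\,d\sigma,\qquad\text{with equality for }\rho=\bar\rho. \tag{3.3}$$

**Conclusion.** By (3.3) and Riesz's rearrangement inequality, $F\ge0$ on all densities of mass $M$. So $M\le M_c$.

If $\beta=0$, then $F(\bar\rho)=0$, which forces $M=M_c$. If also $F(\rho)=0$, equality holds in (3.2), so $\rho$ is a dilate of $\bar\rho$.

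If $\beta>0$, then $F>0$ at mass $M$, so $M<M_c$ by Lemma 2.2(b). The equality in (3.3) reads $\gamma F(\bar\rho)=\beta\int|x|^2\bar\rho$. Finally,
$$F(\rho)+\frac\beta2\int|x|^2\rho\ge\frac{\beta d}{d+2}\int_0^M\Big(\frac w\gamma+\frac{w^{-2/\gamma}}2\Big)\bar r^2\,d\sigma,$$
and the bracket has its unique minimum at $w=1$. ∎

*Proof of Theorem 2.* Minimizers exist by Lemma 2.2. Pushing forward by $x+\varepsilon\xi$ shows that they are $\alpha$-critical and $0$-critical, respectively. The strict rearrangement inequalities [LL, Theorems 3.4 and 3.9] show that they are radial decreasing, after a translation when $M=M_c$. Apply Proposition 3.2. ∎

## 4. Regularity where the mass is small

Fix $0<\theta<\min(1,d-\gamma)$, and define $q>1$ by $d/q'=\theta$.

**Lemma 4.1.** *There are $\varepsilon_0,\kappa\in(0,1)$ such that, if $\rho\in\mathcal A$ and $\rho(B_2)\le\varepsilon_0$, then*
$$\|\rho^m\|_{L^q(B_1)}\le CX,\qquad\int_{B_1}\rho^m\le C\rho(B_2)^\kappa X,\qquad\text{where }X=\int_{B_2}\rho\,(1+|g|).$$

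*Proof.* Let $\Phi(r)=\|\rho^m\|_{L^q(B_r)}$, which is finite by Sobolev's inequality. Interpolation gives $\vartheta\in(0,1)$ with
$$\int_{B_R}\rho^m\le\rho(B_2)^{m\vartheta}\,\Phi(R)^{1-\vartheta}\qquad(R\le2). \tag{4.1}$$

Let $1\le r<R\le2$ and $\delta=R-r$. Take $\varphi\in C_c^\infty(B_r)$ with $\|\varphi\|_{q'}\le1$. By the Calderón–Zygmund and Morrey estimates, $\zeta=\nabla\Delta^{-1}\varphi$ is bounded in $C^{0,1-\theta}$. Let $\eta$ be a cutoff equal to $1$ on $B_r$ and supported in $B_{r+\delta/2}$, with $|\nabla\eta|\le C/\delta$. Use $\xi=\eta\zeta$ in (2.3). Its divergence is $\varphi+\nabla\eta\cdot\zeta$.

If $|x-y|\le\frac12\delta^{1/\theta}$, then $|\xi(x)-\xi(y)|\le C|x-y|^{1-\theta}$ with $C$ independent of $\delta$, and the difference vanishes unless $x,y\in B_R$. By (2.1) with $p=1$, these pairs contribute at most $C\varepsilon_0^{2-m}\Phi(R)$. The other pairs contribute at most $C\delta^{-(\gamma+1)/\theta}\rho(B_2)$. Taking the supremum over $\varphi$ gives
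$$\Phi(r)\le C\varepsilon_0^{2-m}\Phi(R)+\frac C\delta\int_{B_R}\rho^m+C\delta^{-(\gamma+1)/\theta}X .$$
For small $\varepsilon_0$, (4.1) and Young's inequality give $\Phi(r)\le\frac12\Phi(R)+C(R-r)^{-N}X$ for some $N$. The standard iteration lemma [Gi, Lemma 6.1] yields $\Phi(1)\le CX$. The second estimate follows from (4.1) and $\rho(B_2)\le X$, with $\kappa=(m-1)\vartheta$. ∎

Suppose that $\rho(B_{2r}(x))\le\varepsilon\le\varepsilon_0$ for all $x$ in a Borel set $E$. Cover $E$ by balls $B_{r/2}(x_i)$, where the points $x_i\in E$ are $r/2$-separated. Apply the rescaled lemma and (1.2) on each $B_r(x_i)$. The balls $B_{2r}(x_i)$ have bounded overlap, so
$$\int_E\rho^m+\iint_{x\in E,\ |x-y|\le r/2}\frac{\rho(x)\rho(y)}{|x-y|^\gamma}\le C\varepsilon^\kappa\int_{E+B_{2r}}\rho\,\big(r^{-\gamma}+r|g|\big). \tag{4.2}$$

**Lemma 4.2 (localized virial identity).** *If $\rho\in\mathcal A$ and $\mathfrak m=\rho(\{|x|>L/2\})\le\varepsilon_0$, then*
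$$\Big|\gamma F(\rho)+\int\rho g\cdot\xi_L\Big|\le C\mathfrak mL^{-\gamma}+C\mathfrak m^{\kappa+1/2}L\,D(\rho)^{1/2}.$$

*Proof.* The left side is $|\delta F(\rho)[\xi_L-x]|$. The field $\xi_L-x$ vanishes on $B_L$, and its Lipschitz constant is independent of $L$. Pairs with $|x-y|>L/8$ contribute at most $C\mathfrak mL^{-\gamma}$. Bound the rest by (4.2), with $E=\{|x|\ge L\}$ and $r=L/4$, and by Cauchy–Schwarz. ∎

**Lemma 4.3 (global Łojasiewicz inequality).** *For all $\rho\in\mathcal A$,*
$$|F(\rho)|^{1+1/\gamma}\le C\int\rho|g|\le C'D(\rho)^{1/2}.$$

*Proof.* By scaling, it suffices to bound $|F(\rho)|$ when $\int\rho|g|\le1$.

Let $Z=\{x:\rho(B_2(x))>\varepsilon_0\}$. A maximal $4$-separated subset $\{x_j\}$ of $Z$ has at most $\|\rho\|_1/\varepsilon_0$ points. With $R=5$, the balls $B_R(x_j)$ cover $Z+B_1$. Whenever two centres are closer than $4R$, discard one and replace $R$ by $5R$. We end with $R\le C$, with the balls $B_R(x_j)$ still covering $Z+B_1$, and with the balls $B_{2R}(x_j)$ disjoint.

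Let $\xi=\sum_j\xi_R(\cdot-x_j)$. Then
$$\gamma F(\rho)=\delta F(\rho)[\xi-x]-\int\rho g\cdot\xi,$$
and the last term is bounded. The field $\xi-x$ has bounded Lipschitz constant and is constant on each $B_R(x_j)$. So the pressure on $Z$ contributes nothing, nor do pairs with $x\in Z$ and $|x-y|\le\frac12$. Pairs with $|x-y|>\frac12$ contribute at most $C$. The rest is bounded by (4.2) with $E=Z^c$ and $r=1$. ∎

The next lemma says that pressure cannot hold a small amount of mass away from a concentrated core. Let $A=\{1\le|x|<2\}$ and $A^*=\{\frac12\le|x|<4\}$.

**Lemma 4.4.** *Given $a,\delta>0$, there is $\varepsilon>0$ with the following property. If $\rho\in\mathcal A$, $\rho(B_\varepsilon)\ge a$ and $\rho(B_{1/\varepsilon}\setminus B_\varepsilon)\le\varepsilon$, then*
$$\rho(A)\le\delta\,\rho(A^*)+\frac Ca\int_{A^*}\rho|g| .$$

*Proof.* Let $E=\{\frac34<|x|<3\}$. Use $\xi=\eta(x)x$ in (2.3), where $\eta\in C_c^\infty(E)$, $0\le\eta\le1$, and $\eta=1$ on $A$. By (4.2) with $r=\frac18$, the pressure term and the pairs with $|x-y|\le\frac1{16}$ contribute at most $C\varepsilon^\kappa\int_{A^*}\rho(1+|g|)$ in absolute value.

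The other pairs contribute $\int\rho\,\eta\,x\cdot(k_{1/16}*\rho)$. For small $\varepsilon$ we have $x\cdot(k_{1/16}*\rho)\ge ca-C\varepsilon\ge ca/2$ on $E$. Therefore
$$\frac{ca}2\rho(A)\le C\int_{A^*}\rho|g|+C\varepsilon^\kappa\rho(A^*).$$
Take $\varepsilon$ small. ∎

**Lemma 4.5.** *Let $\rho_n\in\mathcal A$ converge vaguely to a measure $\mu$, with $\int\rho_n(1+|g_n|)$ bounded, where $g_n=g[\rho_n]$. Then every atom of $\mu$ has mass at least $\varepsilon_0$. If $\mu$ has no atoms, then it has a density $\rho$, $\rho_n\to\rho$ in $L^m_{loc}$, and $\delta F(\rho_n)[\xi]\to\delta F(\rho)[\xi]$ for all $\xi\in C_c^\infty$.*

*Proof.* If $\mu(\{x\})<\varepsilon_0$, Lemma 4.1 bounds $\rho_n^m$ in $L^q$ near $x$. So $x$ is not an atom. If there are no atoms, $\rho_n^m$ is bounded in $L^q_{loc}$.

In that case, let $\varphi\in C_c^\infty(B_R)$ with $|\varphi|\le1$, and let $|z|\le1$. The field $\zeta=\nabla\Delta^{-1}\varphi$ is bounded in $C^{0,1-\theta/2}$. Hence $\zeta(\cdot+z)-\zeta$ has norm at most $C_R|z|^{\theta/2}$ in $C^{0,1-\theta}$. Multiply it by a fixed cutoff equal to $1$ on $B_{R+1}$, and use the product in (2.3). By (2.1) and the $L^q_{loc}$ bound,
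$$\Big|\int\rho_n^m\,\big(\varphi(\cdot+z)-\varphi\big)\Big|\le C|z|^{\theta/2},$$
with $C$ independent of $n$, $\varphi$ and $z$. By the Riesz–Kolmogorov theorem, $\rho_n^m$ is precompact in $L^1_{loc}$. So $\rho_n\to\rho$ in $L^m_{loc}$.

By (2.1), the double integral in (2.3) converges on each $B_R\times B_R$. The remaining pairs contribute $O(R^{-\gamma-1})$ for large $R$. ∎

## 5. A quantitative symmetry inequality

Let $\rho\in\mathcal A$ and write $x=(x_1,x')$. After modification on a null set, $\rho^m(\cdot,x')$ is a continuous $W^{1,1}(\mathbb R)$ function for every $x'$. Consider the subgraph
$$\Omega=\{(x,h):0<h<\rho(x)\},$$
with Lebesgue measure. For fixed $(x',h)$, its section is a countable union of disjoint bounded open intervals, which we call *segments*. Let $c(x,h)$ be the $x_1$-coordinate of the midpoint of the segment through $(x,h)$. This is a measurable function. Let $\Omega_R$ be the union of the segments on which $|x|<R$ throughout.

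**Proposition 5.1.** *For $\rho\in\mathcal A$, $\beta\ge0$ and $L\ge R$,*
$$\frac1{2(2R)^{\gamma+2}}\iint_{\Omega_R\times\Omega_R}(c-\tilde c)^2+\beta\int_{\Omega_R}c^2\le R\int\rho\,|g+\beta\xi_L|,$$
*where $c$ and $\tilde c$ are the values of the midpoint function at the two integration points.*

*Proof.* We use an elementary sign rule. Let $u$ be bounded and odd, with $u\ge0$ on $(0,\infty)$. Let $p$ be an even probability density, nonincreasing on $(0,\infty)$. Then
$$\int u(a+t)p(t)\,dt=\int_0^\infty u(t)\big[p(t-a)-p(t+a)\big]dt$$
is nonnegative for $a\ge0$ and nonpositive for $a\le0$. This applies when $p$ is a centred uniform density, or the convolution of two such densities.

Let $\psi(s)=\max(-R,\min(s,R))$. Since $\int_\Omega|v(x)|=\int\rho|v|$ for any function $v$,
$$\int_\Omega\psi(c)\,(g+\beta\xi_L)_1\le R\int\rho\,|g+\beta\xi_L| .$$
The factor $\psi(c)$ is constant on segments. By Fubini's theorem, we may therefore average the other factor over each segment. There are three terms.

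*Pressure.* The function $\rho^{-1}\partial_1\rho^m$ is integrable on $\Omega$. Its integral over a segment is the increment of $\frac m{m-1}\rho^{m-1}$. This is zero, because $\rho=h$ at both ends.

*Confinement.* By the sign rule, each segment contributes a nonnegative amount to $\int_\Omega\psi(c)(\xi_L)_1$. On a segment in $\Omega_R$, the integrand has mean $c^2$.

*Attraction.* Let $j(z)=\omega(|z|)z$ be bounded, with $\omega\ge0$. Since $j$ is odd,
$$\int_\Omega\psi(c)\,(j*\rho)_1=\frac12\iint_{\Omega\times\Omega}\big(\psi(c)-\psi(\tilde c)\big)\,j_1(x-y).$$
By the sign rule, each pair of segments contributes a nonnegative amount. The expression is therefore monotone in $\omega$. So it can only decrease if we replace $k_r$ by $(2R)^{-\gamma-2}z\mathbf 1_{\{r<|z|\le2R\}}$. Let $r\to0$, and keep only the pairs of segments in $\Omega_R$. On such a pair $|x-y|<2R$, and the integrand has mean $(2R)^{-\gamma-2}(c-\tilde c)^2$. ∎

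**Definition.** For $\beta\geq 0$, a sequence $\rho_n\in\mathcal A$ is a *$PS_\beta$ sequence* if $\int\rho_n(1+|g_n|)$ is bounded and
$$\int\rho_n|g_n+\beta\xi_{L_n}|\to0\qquad\text{for some }L_n\to\infty .$$

**Corollary 5.2.** *Let $\mu\ne0$ be a vague limit of a $PS_\beta$ sequence. After a translation, which is not needed if $\beta>0$, we have $\mu=a\delta_0+\rho_\infty$ with $a\ge0$ and $\rho_\infty\in L^1$ radial decreasing.*

*Proof.* Let $R>R_0$. A segment that meets $B_{R_0}$ and is not in $\Omega_R$ has length at least $R-R_0$. Hence
$$\big|\{(x,h)\in\Omega\setminus\Omega_R:|x|<R_0\}\big|\le\frac{2R_0\|\rho\|_1}{R-R_0}. \tag{5.1}$$
Write $\Omega_{n,R}$ for the set associated with $\rho_n$. Since $\mu\ne0$, there is $R_1$ with $\liminf|\Omega_{n,R_1}|>0$. Along a subsequence, the mean of $c$ over $\Omega_{n,R_1}$ converges to some $c_0$. Proposition 5.1 and Jensen's inequality give
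$$\int_{\Omega_{n,R}}(c-c_0)^2\to0\qquad\text{for every }R\ge R_1 .$$
If $\beta>0$, they also give $c_0=0$.

Translate each segment of $\Omega_{n,R}$ so that its midpoint becomes $c_0$, and push the measure forward to $\mathbb R^d$. The resulting density $\rho_{n,R}$ is a nonincreasing function of $|x_1-c_0|$ on each line. For $\varphi\in C_c^\infty$ and large $R$, (5.1) gives
$$\limsup_n\Big|\int\varphi\,(\rho_n-\rho_{n,R})\Big|\le\frac{C_\varphi}R .$$
Thus $\mu$ is symmetric about $\{x_1=c_0\}$, and $\partial_1\mu\le0$ on $\{x_1>c_0\}$.

The same holds in every direction. Translate so that the coordinate hyperplanes are symmetry hyperplanes. Then $\mu$ is even. A nonzero finite measure cannot have two distinct parallel symmetry hyperplanes, so all symmetry hyperplanes pass through $0$. Hence $\mu$ is radial, and its radial mollification at scale $\varepsilon$ is nonincreasing in $|x|>\varepsilon$. Let $\varepsilon\to0$. ∎

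## 6. Limits of Palais–Smale sequences

**Theorem 6.1.** *Let $\mu\ne0$ be a vague limit of a $PS_\beta$ sequence. After a translation, which is not needed if $\beta>0$, either $\mu=M_c\delta_0$ or $\mu$ is a radial decreasing $\beta$-critical density. In particular $\mu(\mathbb R^d)\le M_c$.*

*Proof.* Write $\mu=a\delta_0+\rho_\infty$ as in Corollary 5.2.

**Step 1: the case $a=0$.** By Lemma 4.5, $\rho_\infty\in L^m_{loc}$. It is radial decreasing and integrable, so it lies in $L^m$. The same lemma shows that it is $\beta$-critical. By Proposition 3.2 its mass is at most $M_c$, with equality if $\beta=0$.

**Step 2: if $a>0$, then $\rho_\infty=0$.** Let $\delta=1/(4(2^d+1))$. For each small $s$, Lemma 4.4 with parameters $a/2$ and $\delta$ applies to $\mathcal S_s\rho_n$ for large $n$. The Palais–Smale condition gives
$$s^{\gamma+1}\int_{sA^*}\rho_n|g_n|\le4\beta s^{\gamma+2}\rho_n(sA^*)+o(1).$$
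So $\mu(sA)\le2\delta\,\mu(sA^*)$ for small $s$. With $\mu_j=\mu(2^{-j}A)$, this reads
$$\mu_j\le2\delta(\mu_{j-1}+\mu_j+\mu_{j+1})\qquad\text{for large }j .$$
Since $\rho_\infty$ is radial decreasing, $\mu_{j-1}\le2^d\mu_j$. Therefore $\mu_j\le\frac13\mu_{j+1}$. The $\mu_j$ are bounded, so they vanish for large $j$. By monotonicity, $\rho_\infty=0$.

**Step 3: if $\mu=a\delta_0$, then $a=M_c$.** We first extract a bubble. By Lemma 4.5, $a\ge\varepsilon_0$. So there are $r_n\to0$ and $y_n\to0$ with
$$\rho_n(B_{r_n}(y_n))=\max_{|y|\le1}\rho_n(B_{r_n}(y))=\varepsilon_0/2 .$$
For any $\sigma_n\to0$, the sequence $\mathcal S_{\sigma_n,y_n}\rho_n$ is $PS_0$, because the rescaling multiplies $\int\rho_n|g_n|$ by $\sigma_n^{\gamma+1}$.

Along a subsequence, $\mathcal S_{r_n,y_n}\rho_n$ has a nonzero vague limit whose atoms have mass at most $\varepsilon_0/2$. By Lemma 4.5 it has no atoms, and by Step 1 its mass is $M_c$. We can thus choose $s_n\to0$ with
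$$s_n/r_n\to\infty,\qquad \rho_n(B_{s_n}(y_n))\to M_c .$$
In particular $a\ge M_c$.

It remains to show that no mass lies between the scales $s_n$ and $1$. Take any $\sigma_n\in[s_n,1]$. Every vague limit point of $\mathcal S_{\sigma_n,y_n}\rho_n$ has an atom of mass at least $M_c$ at $0$. It has no other mass. This follows from Step 2 along subsequences with $\sigma_n\to0$, and from $\mu=a\delta_0$ along subsequences with $\sigma_n$ bounded below.

Consequently, for large $n$, Lemma 4.4 with parameters $M_c/2$ and $\frac16$ applies to $\mathcal S_{\sigma,y_n}\rho_n$ for all $\sigma\in[s_n,1]$. Also $\rho_n(y_n+\sigma A^*)\to0$ uniformly in these $\sigma$.

Fix $s\in(0,1)$. Let $N_n$ be the sum of $\rho_n(y_n+\sigma A)$ over $\sigma=2^js_n\le s$, $j\ge0$. Summing Lemma 4.4 over these scales gives
$$N_n\le\tfrac16\big(3N_n+o(1)\big)+Cs^{\gamma+1}\int\rho_n|g_n| .$$
Since $\rho_n(B_s(y_n))\le\rho_n(B_{s_n}(y_n))+N_n$, we obtain $a\le M_c+O(s^{\gamma+1})$. Let $s\to0$. ∎

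## 7. Blow-up and subcritical asymptotics

**Lemma 7.1.** *Every solution on $[0,T)$ satisfies*
$$-C(T-t)^{-\gamma\alpha}\le f(t)\le Ct^{-\gamma\alpha}\quad(0<t<T),\qquad\int_0^tD^{1/2}\le Ct^\alpha\quad(0<t\le T/2).$$

*Proof.* By Lemma 4.3, $f'\le-c|f|^{2+2/\gamma}$ a.e. Note that $1+2/\gamma=1/(\gamma\alpha)$.

If $f(t)>0$, then $f^{-1/(\gamma\alpha)}$ is positive and nondecreasing on $[0,t]$, with derivative at least $c$. If $f(t)<0$, then $|f|^{-1/(\gamma\alpha)}$ is positive and nonincreasing on $[t,T)$, with derivative at most $-c$. This gives both bounds on $f$.

For $t\le T/2$ it follows that $\int_{t/2}^tD\le Ct^{-\gamma\alpha}$. Since $1-\gamma\alpha=2\alpha$, Cauchy–Schwarz gives $\int_{t/2}^tD^{1/2}\le Ct^\alpha$. Sum over dyadic intervals. ∎

A *Dirac sequence* is a sequence of solutions $\rho_n$ on $[0,2)$, all of mass $M$, with $\rho_n(0)\to M\delta_0$ narrowly.

**Proposition 7.2.** *For every Dirac sequence, $M\le M_c$. If $M<M_c$, then $\rho_n(1)\to U_M$ in $L^1\cap L^m$. If $M=M_c$, then $\rho_n(1)\to M_c\delta_0$ narrowly.*

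*Proof.* We may pass to subsequences throughout.

**Step 1: truncated moments.** Given $L_n\to\infty$, put $I_n(t)=\int V_{L_n}\rho_n(t)$. Call $(L_n)$ *admissible* if $I_n(0)\to0$. Every sequence tending to infinity slowly enough is admissible.

For admissible $(L_n)$, (2.4) and Lemma 7.1 give
$$I_n(t)\le2I_n(0)+Ct^{2\alpha}\qquad(0\le t\le1). \tag{7.1}$$
So the mass outside $B_{L_n/2}$ is $O(L_n^{-2})$. Put $e_n=I_n'-\gamma f_n$. Lemma 4.2 gives $|e_n|\le CL_n^{-2\kappa}(1+D_n^{1/2})$ a.e., where $D_n=D(\rho_n)$. Hence
$$\int_0^1|e_n|\,dt\to0. \tag{7.2}$$

By (7.1), $\rho_n(1)$ is tight. We claim that
$$\rho_n(1)\to\mu\ \text{narrowly}\quad\Longrightarrow\quad I_n(1)\to\frac12\int|x|^2d\mu . \tag{7.3}$$
This holds if $L_n\to\infty$ slowly enough. By (7.2), $I_n(1)=\gamma\int_0^1f_n+o(1)$, and the integral does not depend on $L_n$. So (7.3) holds for every admissible sequence.

**Step 2: an almost self-similar time.** Fix an admissible $(L_n)$, and define
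$$G_n(t)=t^{\gamma\alpha}f_n(t)+\alpha t^{-2\alpha}I_n(t),\qquad \Delta_n(t)=t^{1+\gamma\alpha}\int\rho_n\Big|g_n+\frac\alpha t\xi_{L_n}\Big|^2 .$$
The singular part of the derivative of $G_n$ is nonpositive. Using $\gamma f_n=I_n'-e_n$, (2.4) and $|\xi_L|^2\le2V_L$, we find
$$G_n'\le-t^{\gamma\alpha}\Big(D_n-\frac{2\alpha}tI_n'+\frac{2\alpha^2}{t^2}I_n\Big)-\alpha t^{-2\alpha}e_n\le-\frac{\Delta_n}t+\alpha t^{-2\alpha}|e_n| .$$
Choose $s_n\to0$ so slowly that $s_n^{-2\alpha}\big(I_n(0)+\int_0^1|e_n|\big)\to0$. Then, uniformly for $s\in[s_n,1]$,
$$G_n(1)+\int_s^1\Delta_n\,\frac{dt}t\le G_n(s)+o(1). \tag{7.4}$$
By Lemma 7.1 and (7.1), $G_n(s_n)\le C$ and $G_n(1)\ge-C$. Since $\int_{s_n}^1dt/t\to\infty$, there are times $t_n\in(s_n,1)$ with
$$\Delta_n(t_n)\to0,\qquad\rho_n(t_n)\in\mathcal A,\qquad F(\rho_n(t_n))=f_n(t_n).$$

Rescale by putting
$$\tilde\rho_n(t)=\mathcal S_{t_n^\alpha}\rho_n(t_nt),\qquad\tilde L_n=t_n^{-\alpha}L_n,\qquad u_n=\tilde\rho_n(1).$$
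The corresponding truncated moment satisfies $\tilde I_n(0)=t_n^{-2\alpha}I_n(0)\to0$. So $\tilde\rho_n$ is a Dirac sequence, and $(\tilde L_n)$ is admissible for it. By Step 1, $\tilde I_n(1)$ is bounded and $u_n$ is tight. Moreover
$$\int u_n\big|g[u_n]+\alpha\xi_{\tilde L_n}\big|^2=\Delta_n(t_n)\to0 .$$
Thus $D(u_n)$ is bounded and $u_n$ is a $PS_\alpha$ sequence. Its narrow limit $\mu$ has mass $M$. Theorem 6.1 gives $M\le M_c$. Together with Proposition 3.2, it also gives $\mu=U_M$ if $M<M_c$, and $\mu=M_c\delta_0$ if $M=M_c$.

**Step 3: return to time $1$.** By Lemma 4.2,
$$\gamma F(u_n)=-\int u_n\,g[u_n]\cdot\xi_{\tilde L_n}+o(1)=\alpha\int u_n|\xi_{\tilde L_n}|^2+o(1)\le2\alpha\tilde I_n(1)+o(1).$$
Hence
$$G_n(t_n)=F(u_n)+\alpha\tilde I_n(1)\le\gamma^{-1}\tilde I_n(1)+o(1).$$
Apply (7.3) to $\tilde\rho_n$, and (7.4) with $s=t_n$. This gives
$$\limsup_n\big[F(\rho_n(1))+\alpha I_n(1)\big]\le\frac1{2\gamma}\int|x|^2d\mu . \tag{7.5}$$

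If $M=M_c$, the right side is $0$ and $F\ge0$. So $I_n(1)\to0$, as required.

If $M<M_c$, the right side equals $F(U_M)+\frac\alpha2\int|x|^2U_M$, by Proposition 3.2. By (1.2), $\rho_n(1)$ is bounded in $L^m$. By (7.3), (7.5) and the narrow continuity of $W$, any narrow limit is a minimizer, hence equals $U_M$. Then (7.5) forces $H(\rho_n(1))\to H(U_M)$. So the convergence is strong in $L^m$, and in $L^1$ by tightness. ∎

**Proof of Theorem 1.** Suppose the estimate fails. Then there are solutions $\rho_n$ of mass $M>M_c$ on $[0,T_n)$, and radii $R_n$, with
$$\int_{|x|>R_n}\rho_n(0)\le\frac1n,\qquad T_n>2(nR_n)^{\gamma+2}.$$
The solutions $\mathcal S_{nR_n}\rho_n((nR_n)^{\gamma+2}t)$ form a Dirac sequence. This contradicts Proposition 7.2. Every integrable datum satisfies the hypothesis for some $R$, so no solution is global. ∎

**Proof of Theorem 3(1).** For any $t_n\to\infty$, the solutions $\mathcal S_{t_n^\alpha}\rho(t_nt)$ form a Dirac sequence. Apply Proposition 7.2. ∎

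## 8. The critical mass

At the critical mass, the energy controls everything outside the core.

**Lemma 8.1.** *Put $Y(r)=\int_{|x|>r}(\rho+\rho^m)$. There are $a,\varepsilon_1>0$, with $\operatorname{supp}Q\subset B_a$, such that the following holds. If $\rho$ has mass $M_c$, $H(\rho)=1$ and $Y(a)\le\varepsilon_1$, then $Y(2a)\le CF(\rho)$.*

*Proof.* Let $r_j=(2-2^{-j})a$ and $Y_j=Y(r_j)$. Suppose that $Y_i\le2^{-(\gamma+1)i}\varepsilon_1$ for $i\le j$. This holds for $j=0$.

Split $\rho$ at $|x|=r_{j+1}$ into an inner part $\rho_1$ and an outer part $\rho_2$. For small $\varepsilon_1$, (1.2) gives $F(\rho_1)\ge c\|\rho_2\|_1$ and $F(\rho_2)\ge\frac12H(\rho_2)$.

On $\{|x|>r_{j+1}\}$, the potential of $\rho\mathbf 1_{B_{r_j}}$ is at most
$$Ca^{-\gamma}\Big(M_c+\sum_{i<j}2^{\gamma i}Y_i\Big)\le Ca^{-\gamma}.$$
The rest of the interaction between $\rho_1$ and $\rho_2$ is at most $W(\rho\mathbf 1_{\{|x|>r_j\}})\le CY_j^{3-m}$. For large $a$ we conclude that
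$$Y_{j+1}\le C_1F(\rho)+C\varepsilon_1^{2-m}Y_j .$$
If $Y_{j+1}\le2C_1F(\rho)$, we are done. Otherwise $Y_{j+1}\le2^{-(\gamma+1)}Y_j$ for small $\varepsilon_1$, and the induction continues. If it never stops, then $Y(2a)=0$. ∎

**Proof of Theorem 3(2).** By Proposition 7.2, $\mathcal S_{t^\alpha}\rho(t)\to M_c\delta_0$. Hence $t^{\gamma\alpha}H(\rho(t))\to\infty$, that is, $\lambda(t)=o(t^\alpha)$. Since $0\le f(t)\le Ct^{-\gamma\alpha}$, we have $\lambda^\gamma f\to0$. Lemma 2.2(b) and Theorem 2 now provide the points $x(t)$. By Lemma 8.1, for large $t$,
$$\int_{|x-x(t)|>2a\lambda(t)}\big(\lambda(t)^{-\gamma}\rho+\rho^m\big)\le Cf(t). \tag{8.1}$$

*The scale is almost monotone.* Fix a large $N\ge16a$. Suppose that $\lambda\le\ell$ on $[t_1,t_2]$, and put $L=N\ell$. Below, $o(1)$ refers to $t_1\to\infty$, uniformly in $t_2$ and $\ell$. Define
$$\Phi_y(t)=\int V_L(x-y)\rho(t,x)\,dx,\qquad I(t)=\min_y\Phi_y(t),\qquad c_Q=\frac12\int|x|^2Q .$$
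Up to an error $o(1)\ell^2$, the quantity $\Phi_y(t)$ equals $c_Q\lambda^2+\frac{M_c}2|y-x(t)|^2$ if $|y-x(t)|\le L/4$, and is at least $cL^2$ otherwise. So the minimum is attained within $L/4$ of $x(t)$, and
$$I(t)=c_Q\lambda(t)^2+o(1)\ell^2 .$$

Since $|\Phi_y'|\le CLD^{1/2}$ for every $y$, the function $I$ is absolutely continuous. At a Lebesgue point of $t\mapsto\rho g\in L^1$, all the $\Phi_y$ are differentiable. Hence, for a.e. $t$, $I'(t)=\Phi_y'(t)$ at a minimizing $y$. By (8.1), the mass $\mathfrak m$ outside $B_{L/2}(y)$ is at most $C\lambda^\gamma f$. Lemma 4.2 and Young's inequality give, for $N$ large,
$$I'\ge\gamma f-C\mathfrak mL^{-\gamma}-CL^{\gamma+2}D\ge\frac\gamma2f-CL^{\gamma+2}D .$$
Integrating, we obtain
$$c_Q\lambda(t_2)^2\ge c_Q\lambda(t_1)^2+\frac\gamma2\int_{t_1}^{t_2}f-\big(o(1)+C\ell^\gamma f(t_1)\big)\ell^2 . \tag{8.2}$$

Given large $t_0<t_2$, take $\ell=\sup_{[t_0,t_2]}\lambda$. Choose $t_1\in[t_0,t_2]$ with $\lambda(t_1)$ arbitrarily close to $\ell$. Since $\lambda^\gamma f\to0$, (8.2) gives $\lambda(t_2)\ge(1-o(1))\lambda(t_0)$ as $t_0\to\infty$, uniformly in $t_2$. Hence $\lambda$ has a limit in $(0,\infty]$.

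*Convergence of the centre.* Suppose $\lambda_\infty<\infty$, and take $\ell=2\lambda_\infty$. Then (8.2) gives $\int^\infty f<\infty$. If a Lipschitz field $\xi$ is constant on $B_L(y)$, then (2.3) and (1.2) give
$$|\delta F(\rho)[\xi]|\le C_L\operatorname{Lip}(\xi)\int_{|x-y|>L/2}(\rho+\rho^m). \tag{8.3}$$
Let $y=x(t_1)$ and $Z(t)=\int\xi_L(x-y)\rho(t,x)\,dx$. As long as $|x(t)-y|\le L/4$, we have
$$Z(t)=M_c(x(t)-y)+o(1),\qquad|Z'|\le C_Lf,$$
the latter by (8.1) and (8.3). Narrow continuity gives $\limsup_{s\to t}|x(s)-x(t)|=o(1)$. A continuity argument therefore yields $\sup_{t\ge t_1}|x(t)-x(t_1)|=o(1)$. So $x(t)$ converges, and $\rho(t)$ converges to a translate of a dilate of $Q$. ∎

**Proof of Theorem 3(3).** Assume $\int|x|^2\rho(0)<\infty$ and $\lambda_\infty<\infty$. We show that $\int|x|^{\gamma+2}\rho(0)<\infty$. Translate so that $x(t)\to0$.

For $R\ge L$ and large $t_1\le t$, (8.1) and (8.3) with $\xi=x-\xi_R$ give
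$$\int\big(\tfrac12|x|^2-V_R\big)\rho(t)\le\int\big(\tfrac12|x|^2-V_R\big)\rho(t_1)+C_L\int_{t_1}^\infty f .$$
So the second moments have uniformly small tails as $t\to\infty$.

Enlarge $L$ so that the mass outside $B_{L/2}$ is at most a small $\varepsilon$ for all $t\ge0$. For $R>2L$, define $\varphi$ by $\varphi(0)=0$ and
$$\nabla\varphi=\omega\,x,\qquad\omega=\big(\min(|x|,R)^\gamma-(2L)^\gamma\big)_+ .$$
Then $\Delta\varphi\ge\omega$, $|\nabla\varphi|\le|x|^{\gamma+1}$ and $|\nabla^2\varphi|\le C\min(|x|,R)^\gamma$.

In the double integral in $\delta F(\rho)[\nabla\varphi]$, we may assume $|x|\ge|y|$ and $|x|>2L$. Pairs with $|x-y|>|x|/2$ contribute at most $C\rho(\{|x|>L\})$. By (1.2) on dyadic shells, the other pairs contribute at most
$$C\varepsilon^{2-m}\int_{|x|>L}\big(\omega+(2L)^\gamma\big)\rho^m .$$
For small $\varepsilon$, the pressure term absorbs the part containing $\omega$. Therefore
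$$\frac d{dt}\int\varphi\rho\ge-C_L\int_{|x|>L}(\rho+\rho^m).$$
The right side does not depend on $R$. It is integrable on $(0,\infty)$: use (8.1) for large times and (4.2) on bounded intervals. Since $\int\varphi\rho(t)\to0$ as $t\to\infty$, the integral $\int\varphi\rho(0)$ is bounded uniformly in $R$. Let $R\to\infty$. ∎

## 9. Existence of solutions

The free energy solutions of [BCL] lie in $C([0,T);L^1)$ and have finite initial second moment. On compact time intervals they are bounded and satisfy $\rho^{m-1/2}\in L^2_tH^1_x$. So $\rho(t)\in\mathcal A$ for a.e. $t$, and both $\rho^{-1}\nabla\rho^m$ and $k*\rho$ lie in $L^2(\rho\,dx\,dt)$ on such intervals.

The chain rule for the displacement convex functional $H$ [AGS, §10.1.2 and Theorem 10.4.6] gives $H'=-\int g\cdot\nabla\rho^m$. Smoothing the kernel gives $W'=\int\rho\,g\cdot(k*\rho)$, since the smoothed forces converge uniformly. Thus $F'=-D$, and these are solutions in our sense.

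**Proposition 9.1.** *Let $\rho_0\in L^1\cap L^m$ be nonnegative, with mass $M>0$ and finite second moment. There is a solution on some $[0,T)$ with $\rho(0)=\rho_0$, such that either $T=\infty$ or $\limsup_{t\uparrow T}\|\rho(t)\|_m=\infty$. If $M\le M_c$, then $T=\infty$.*

*Proof.* Let $K^\varepsilon=\gamma^{-1}(|x|^2+\varepsilon^2)^{-\gamma/2}$, and mark the associated objects by $\varepsilon$. This kernel has bounded Hessian. So the theory of semiconvex Wasserstein gradient flows [AGS, Chapters 10–11] gives a global solution $\rho^\varepsilon$ starting from $\rho_0$. It lies in $\mathcal A$ for $t>0$ and satisfies the energy identity.

*Uniform bounds.* By (2.2), there is $\delta>0$ such that $|W^\varepsilon-W^\delta|\le\frac18$ for all $\varepsilon\le\delta$, on densities of mass $M$ with $H\le H(\rho_0)+1$. Also $|\frac d{dt}W^\delta(\rho^\varepsilon)|\le\frac12D^\varepsilon+C_\delta$. As long as $H(\rho^\varepsilon)\le H(\rho_0)+1$, the energy identity gives
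$$H(\rho^\varepsilon(t))+\frac12\int_0^tD^\varepsilon\le H(\rho_0)+\frac14+C_\delta t .$$
By continuity, this holds on an interval $[0,\tau]$ that depends only on $M$ and an upper bound for $H(\rho_0)$. Lemma 2.1 with small $r$ then bounds $\|\nabla(\rho^\varepsilon)^m\|_1$ by a multiple of $1+(D^\varepsilon)^{1/2}$, uniformly in $\varepsilon$.

*Passage to the limit.* The curves are equicontinuous in the Wasserstein distance. Along a subsequence, $\rho^\varepsilon(t)\to\rho(t)$ narrowly for all $t\le\tau$. The gradient bound and the inequality $\|u(\cdot+z)-u\|_m^m\le|z|\,\|\nabla u^m\|_1$ upgrade this to strong convergence in $(L^1\cap L^m)((0,\tau)\times\mathbb R^d)$.

By [AGS, Theorem 5.4.4], $\rho^\varepsilon g^\varepsilon\rightharpoonup\rho v$ for some $v$ with $\int_s^t\!\int\rho|v|^2\le\liminf\int_s^tD^\varepsilon$. By Lemma 2.1, distances at most $r$ contribute $O(r^\nu)$ to $\rho^\varepsilon(k^\varepsilon*\rho^\varepsilon)$ in $L^1_{t,x}$, uniformly in $\varepsilon$. The remaining part converges to $\rho\,(k_r*\rho)$. Hence
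$$\nabla\rho^m=\rho v-\lim_{r\to0}\rho\,(k_r*\rho)\in L^1_{t,x}.$$
So $\rho(t)\in\mathcal A$ and $g=v$ for a.e. $t$. By Helly's theorem, the energies $F^\varepsilon(\rho^\varepsilon(t))$ converge along a subsequence to a nonincreasing $f$. Lower semicontinuity, (2.2) and the strong convergence give the required properties of $f$.

Restarting at time $\tau$ and iterating gives the stated alternative.

*Global existence.* If $M<M_c$, then (1.2) bounds $H$. If $M=M_c$, we argue as in [BCL]. Suppose $T<\infty$. Since $\int_0^TD\le f(0)$, the curve converges in the Wasserstein distance as $t\uparrow T$. Since $H$ is unbounded and $F$ is bounded, Lemma 2.2(b) shows that the limit is a Dirac mass. But the centre of mass is conserved and $\frac d{dt}\int|x|^2\rho=2\gamma F\ge0$. So the variance cannot tend to $0$. ∎
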